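\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title[Parity and ergodicity for Poincar\'e's algorithm]{Parity and ergodicity for Poincar\'e's continued fraction algorithm, using its invertible extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Poincar\'e's algorithm sorts $n$ positive numbers and replaces them by their successive differences. Its almost everywhere behavior has been known for $n=2$ and $n=3$. We give two results, both read off the fibers of a volume preserving invertible extension. First, for every $n$, almost every orbit tends to the origin if $n$ is even, and to a nonzero vector if $n$ is odd. Hence the algorithm is not ergodic in any odd dimension. Second, the algorithm is ergodic for $n=4$. As an application, we find the ergodic components for $n=5$. The Daniels--Parry map is thus ergodic for $n=4$ and $n=5$. Ergodicity for even $n\ge 6$ remains open.
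\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical overview}
The subtractive Euclidean algorithm replaces two positive numbers by their difference and the smaller of the two. In 1884, Poincar\'e \cite{Po} proposed an analog for three numbers, and his rule makes sense for any number of them. Given $x\in(0,\infty)^n$, let $\sigma$ be the permutation with $x_{\sigma 1}>\dots>x_{\sigma n}$, and set
\begin{equation}\label{e:T}
Tx=T_nx=(x_{\sigma 1}-x_{\sigma 2},\ \dots,\ x_{\sigma (n-1)}-x_{\sigma n},\ x_{\sigma n}).
\end{equation}
The induced map $\overline T_n$ on rays reappeared in 1962, in work of Daniels \cite{D} and Parry \cite{Pa} on random sequences of permutations. The question of its ergodicity dates from then. It is called the Daniels--Parry map; see \cite{S}.

For $n=2$ the map $T$ is ergodic with respect to Lebesgue measure, and even exact \cite{N,MN}. In 1995, Nogueira \cite{N} showed that the case $n=3$ is quite different. Almost every orbit has a nonzero limit, so that $T_3$ is not ergodic, although $\overline T_3$ is. The expectation, which to our knowledge goes back to Nogueira, is that parity decides in general: $T_n$ should be ergodic exactly when $n$ is even.

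Since then, ergodicity has been proved for many other homogeneous algorithms by Chaika and Nogueira \cite{CN}, and Fougeron \cite{F} has given a general criterion for projective ones. These results rest on quick returns to bounded distortion, and do not apply to \eqref{e:T}. We know of no earlier proof or disproof of the ergodicity of $T_n$ for any $n\ge4$.

\subsection{Motivation, two main results}
Calta, Kraaikamp and Schmidt \cite{CKS} prove ergodicity of piecewise M\"obius interval maps by way of a planar extension. This is a measure preserving bijection that acts on the fibers by the inverse transposes of the given matrices. Bounds on the fibers give bounded distortion, and hence ergodicity. They also pass properties between two systems whose digits agree off a controlled set.

We carry this approach over to \eqref{e:T}. The extension is explicit, but it has infinite mass and its fiber coordinate is unbounded, so the theorems of \cite{CKS} are not available. We instead follow the fiber coordinate as it degenerates. Its logarithms form a system of $n$ particles moving up a line, which we compare with neighboring systems in which certain digits are suppressed.

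We show that the particles can only travel in pairs. When $n$ is odd, one is therefore left behind. This gives Theorem~\ref{t:parity}: {\em almost every orbit tends to the origin when $n$ is even, and to a nonzero vector when $n$ is odd.} In particular, it proves the odd half of the parity conjecture, in all dimensions.

When $n=4$ there are two pairs, which overtake one another again and again. We use the invariant measure of the extension, and a time reversing symmetry, to show that the fiber coordinate returns to a bounded set. This gives Theorem~\ref{t:four}: {\em $T_4$ is ergodic, and $\overline T_4$ is conservative.}

We do not prove ergodicity for even $n\ge6$. There we obtain only the convergence to the origin.

\medskip\noindent
{\bf Convention.} Null sets are ignored. The letters $C,c$ denote positive constants, which may change from line to line and depend only on $n$ unless we say otherwise.

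\subsection{Outline}
Section~\ref{s:back} sets up the extension and its fiber chain. Sections~\ref{s:parity} and~\ref{s:four} state and prove the first and second main results. Section~\ref{s:app} combines them.

\section{Background}\label{s:back}
The constructions of \S\S\ref{ss:ext} and~\ref{ss:chain} are not new. Extensions by transposed matrices are treated by Arnoux and Nogueira \cite{AN}. The exponential variables go back to \cite{D}, and the view of the fiber coordinate as a random walk is that of Kerckhoff \cite{K} and of \cite{F}.

\subsection{The invertible extension}\label{ss:ext}
Let $\mathcal C=(0,\infty)^n$ and $Y=\{y\in\mathcal C: y_1\le\dots\le y_n\}$. For a permutation $\sigma$, define the nonnegative unimodular matrix $M_\sigma$ by
\[
(M_\sigma y)_k=y_{\sigma1}+\dots+y_{\sigma k}.
\]
The branch of $T$ with digit $\sigma$ is $(M_\sigma^{t})^{-1}$, and it maps onto $\mathcal C$. Set
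\[
\mathcal T(x,y)=(Tx,\,M_{\sigma(x)}y),\qquad (x,y)\in\mathcal C\times Y .
\]
This is a bijection. Indeed, the successive differences of $M_\sigma y$ are the $y_{\sigma k}$, and sorting them recovers both $y$ and $\sigma$. It preserves Lebesgue measure and the scalar product $x\cdot y$, and hence the measure $e^{-x\cdot y}\,dx\,dy$. We write $\mathcal T^t(x,y)=(x(t),y(t))$, and
\[
z_k=\log y_k,\qquad u_k=z_{k+1}-z_k,\qquad r_k=e^{-u_k},\qquad D=z_n-z_1 ,
\]
with $r_0=r_n=0$ and $z_{n+1}=+\infty$. We call $z_k$ the position of {\em particle} $k$.

The map $\mathcal T$ commutes with the scalings $(x,y)\mapsto(x/\lambda,\lambda y)$. Let $\Omega$ be the quotient by these. It has coordinates $\xi_k=x_ky_k$ and $u_1,\dots,u_{n-1}$, and $\mathcal T$ acts on it bijectively, preserving
\[
dm=e^{-\xi_1-\dots-\xi_n}\,d\xi\,du .
\]
Let $\iota$ exchange $x_k$ with $y_k$ for every $k$, and then reorder the indices so that the new $y$ lies in $Y$. It preserves $m$. Now $\mathcal T$ sorts the pairs $(x_k,y_k)$ by decreasing $x_k$, and takes differences of the $x_k$ and partial sums of the $y_k$. Its inverse does the same with the two letters exchanged. Thus
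\begin{equation}\label{e:reverse}
\iota\circ\mathcal T\circ\iota=\mathcal T^{-1}.
\end{equation}

\subsection{The fiber chain}\label{ss:chain}
Let $\PP_y$ be the law on $\mathcal C$ under which the $x_k$ are independent and exponential with rates $y_k$. It is equivalent to Lebesgue measure, and is the conditional law of $x$ given $y$ under the invariant measure. By a change of variables, the digit $\sigma$ has probability
\begin{equation}\label{e:p}
p(y,\sigma)=\prod_k \frac{y_k}{(M_\sigma y)_k},
\end{equation}
and given this digit, $Tx$ has law $\PP_{M_\sigma y}$. So $y(t)$ is a Markov chain under $\PP_y$, and given the first $t$ digits, $x(t)$ has law $\PP_{y(t)}$. Formula \eqref{e:p} also holds for a word $w$ in the digits, with $M_w$ the corresponding product. {\em Step $t$} leads from time $t$ to time $t+1$.

\subsection{Jumps and pushes}
Let $J_k$ be the event that $\{\sigma1,\dots,\sigma k\}\ne\{1,\dots,k\}$. We then say that particle $k$ {\em jumps}. We always have $(M_\sigma y)_k\ge y_1+\dots+y_k$, with equality off $J_k$. Therefore
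\begin{equation}\label{e:move}
\begin{aligned}
z_k(t+1)-z_k(t)&\ge \tfrac12\, r_{k-1}(t)&&\text{always},\\
z_k(t+1)-z_k(t)&\le n\, r_{k-1}(t)&&\text{off }J_k,\\
z_k(t+1)&\ge z_{k+1}(t)&&\text{on }J_k .
\end{aligned}
\end{equation}
In words, a particle is pushed by the one below it, and may jump to the one above it. The {\em push} received by particle $k$ between times $s$ and $t$ is
\[
\pi_k(s,t)=\sum_{s\le v<t}r_{k-1}(v).
\]
From \eqref{e:p} and $\PP_y(x_i<x_l)=y_i/(y_i+y_l)$ we get, for $l>k$,
\begin{equation}\label{e:rates}
p(y,\mathrm{id})\ge\frac1{n!},\qquad p\big(y,(k\ \,k{+}1)\big)\ge \frac{r_k}{n!},\qquad
\PP_y\big(l\in\{\sigma1,\dots,\sigma k\}\big)\le \frac{n\,y_k}{y_l}.
\end{equation}
In particular $c\,r_k\le\PP_y(J_k)\le C r_k$. It follows that for any stopping time $s$ and any $a>0$,
\begin{equation}\label{e:clock}
\PP\big(\exists\, t:\ \pi_{k+1}(s,t)\ge a\text{ and no }J_k\text{ occurs at a step in }[s,t)\big)\le e^{-a/n!},
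\end{equation}
since $\exp(\pi_{k+1}(s,t)/n!)$, killed at the first $J_k$, is a supermartingale.

\subsection{Regular continued fractions}\label{ss:cf}
The following classical facts are used only in Lemma~\ref{l:race}; see \cite{IK}, and \cite{L} for the last. Let $a_i$ be the partial quotients and $q_i$ the denominators of a number distributed by Gauss measure.
\begin{enumerate}
\item[(CF1)] Given $a_1,\dots,a_i$, the number $[0;a_{i+1},a_{i+2},\dots]$ has a density between two absolute positive constants.
\item[(CF2)] The stationary sequence $(a_i)$ is $\psi$-mixing at an exponential rate. Hence $\sum_{i\le N}\min(a_i,M)$ has variance $O(NM)$. Its mean is $O(N\log M)$.
\item[(CF3)] The mean of $(\log q_N-\kappa N)^2$ is $O(N)$, where $\kappa=\pi^2/(12\log2)$.
\item[(CF4)] The variable $(a_1+\dots+a_N)/N-\log_2N$ converges in distribution to a nondegenerate stable law of index one.
\end{enumerate}

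\section{Pairing of the particles implies that parity decides the limit}\label{s:parity}

\subsection{Statement of first main result}

\begin{Thm}\label{t:parity}
Let $n\ge2$. The following hold for Lebesgue almost every $x\in\mathcal C$.
\begin{enumerate}
\item[i.)] If $n$ is even, then $t^A\,T^tx\to0$ for every $A>0$.
\item[ii.)] If $n$ is odd, then the first coordinate of $T^tx$ is the largest for all large $t$, and $T^tx\to(\gamma(x),0,\dots,0)$ with $\gamma(x)>0$.
\end{enumerate}
In particular, $T_n$ is not ergodic when $n$ is odd.
\end{Thm}

\subsection{Windows and censored chains}
The induction requires a slightly larger class of processes.

\begin{Def}
A {\em chain of class $k$} is a process $y(t+1)=M_\sigma y(t)$ of the following kind. At each step some of the events $J_1,\dots,J_{k-1}$, chosen as a function of the past, are forbidden. The digit $\sigma$ is drawn from $p(y(t),\cdot)$ conditioned on no forbidden event occurring.
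\end{Def}

The classes increase with $k$, and all contain the fiber chain. The identity is never forbidden. So the upper bound in \eqref{e:rates} holds in every class, up to a factor $n!$. The lower bound for the probability of $J_k$, and hence \eqref{e:clock}, holds in class $k$.

\begin{Def}
A state $y$ has a {\em $(j,b)$-window} if $z_j\le0$ and $z_{j+1}\ge b$. Given $b$, we set
\[
t_b=\lfloor e^{\sqrt b}\rfloor,\qquad H_k=\frac b2+\frac{kb}{4n},\qquad \hat z_k=\min\big(\max(z_k,0),H_k\big).
\]
\end{Def}

Throughout, $b$ is large. We call an event {\em likely} if it has probability $1-O(1/b)$, uniformly in the chain and in its initial state.

The next result says that the particles below a window cross it in the pairs $(j-1,j)$, $(j-3,j-2)$, and so on. The upper member of a pair cannot go far without being pushed, and so its partner stays close.

\begin{Prop}\label{p:pair}
There is $\beta\ge2$, depending only on $n$, with the following property. Let $1\le k\le j\le n$ with $j-k$ even, let $y(0)$ have a $(j,b)$-window, and put $\ell=(\log b)^\beta$.
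\begin{enumerate}
\item[a)] For a chain of class $k$, it is likely that
\[
\hat z_k(t)-\hat z_k(s)\le\ell\quad\text{whenever } s\le t\le t_b\text{ and }\pi_k(s,t)\le2 .
\]
\item[b)] For $k\ge2$ and a chain of class $k-1$, it is likely that
\[
z_k(t)\le\max(z_{k-1}(t),0)+\ell\quad\text{whenever } t\le t_b\text{ and }z_{k-1}(t)\le H_{k-1}.
\]
\end{enumerate}
\end{Prop}

Suppose that the event in b) holds. While $0\le z_{k-1}\le H_{k-1}$, we then have $z_k\in[0,b]$, and $z_k$ gains at least $e^{-\ell}/2$ at each step. Thus
\begin{equation}\label{e:quick}
\#\{t\le t_b:\ 0\le z_{k-1}(t)\le H_{k-1}\}\le 2be^{\ell}+1\le e^{2\ell}.
\end{equation}

Both statements weaken as $\beta$ grows. So the proposition follows from the next two lemmas, by induction on $j-k$.

\subsection{Proof of pairing}

\begin{Lem}
For given $k\ge 2$ and $j$, statement a) with exponent $\beta$ implies statement b) with exponent $\beta+3$.
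\end{Lem}

\begin{proof}
Let $s_0\ge1$ and $s_1$ be the first times at which $z_k>0$ and $z_k>H_k$. By \eqref{e:move}, $\pi_k(s_0,s_1)\le2b+1$. Cut $[s_0,s_1)$ into successive stretches, each ending as soon as its push reaches $\log^2b$. By \eqref{e:clock}, it is likely that every complete stretch contains a $J_{k-1}$. Assume this and the event in a).

Let $s_0\le t\le\min(s_1,t_b)$. Let $s$ be the last step in $[s_0,t)$ with a $J_{k-1}$, or $s=s_0-1$ if there is none. Then $\hat z_k(s)\le\max(z_{k-1}(t),0)$ and $\pi_k(s,t)\le2\log^2b+3$. Splitting $[s,t]$ into pieces of push at most $2$ gives
\[
\hat z_k(t)\le\max(z_{k-1}(t),0)+\ell\log^3b .
\]
For $t<s_1$ this is the desired bound. For $t=s_1$ it forces $z_{k-1}(s_1)>H_{k-1}$, so that nothing is claimed from then on. For $t<s_0$ the bound is trivial.
\end{proof}

\begin{Lem}
Let $i\ge0$ be even. Suppose that b) holds with exponent $\beta\ge2$ whenever $j-k<i$. Then a) holds with exponent $3\beta+3$ whenever $j-k\le i$.
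\end{Lem}

\begin{proof}
Fix $k$, let $j-k\le i$ be even, and write $\ell=\ell(b)=(\log b)^\beta$.

{\bf Step 1: Particle $k$ makes no long jumps.}
Consider a chain of class $k+1$. Let $\mathcal G$ be the event that the following three statements hold.
\begin{itemize}
\item The conclusion of b) holds for each of the indices $k+2,k+4,\dots,j$.
\item No step of $z_k$ before time $t_b$ exceeds $2\sqrt b$.
\item At no step before $t_b$ does $\{\sigma1,\dots,\sigma k\}$ contain an index $l$ with $\ell<z_l\le H_{k+1}$ and $z_l\ge z_k+3\ell$.
\end{itemize}
The first is likely by hypothesis. By \eqref{e:rates}, the second fails with probability at most $Ct_be^{-2\sqrt b}$. Given the first, \eqref{e:quick} shows that each particle $l>k$ lies in $(\ell,H_{k+1}]$ at no more than $e^{2\ell}$ times up to $t_b$. (For the upper member of a pair, $z_l>\ell$ forces $z_{l-1}>0$. For $l>j$ we have $z_l\ge b$.) At each of the first $e^{2\ell}$ such times, the event excluded by the third statement has conditional probability at most $Ce^{-3\ell}$. Hence $\mathcal G$ is likely.

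On $\mathcal G$, let $t<t_b$ and $z_k(t)\le H_k$. Any $l\in\{\sigma1,\dots,\sigma k\}$ has $z_l(t)\le z_k(t+1)\le H_{k+1}$, and therefore $z_l(t)\le\hat z_k(t)+3\ell$. We conclude that
\begin{equation}\label{e:short}
z_k(t+1)\le\hat z_k(t)+4\ell,\quad\text{and $J_k$ does not occur if }z_{k+1}(t)>\hat z_k(t)+3\ell .
\end{equation}

{\bf Step 2: A small chance of being left behind.}
Say that particle $k$ {\em escapes} if $z_k(t)\ge b/2$ for some $t\le t_b$ with $\pi_k(0,t)\le2$. Let $\theta(b)$ be the supremum of the probability of escape, over all chains of class $k$ and all $(j,b)$-windows with $j-k$ even and at most $i$. We claim that
\begin{equation}\label{e:weak}
\theta(b)\le1-e^{-C\ell(b)} .
\end{equation}

Given such a chain, form a second one by also forbidding $J_k$ whenever $z_k>0$ and $z_{k+1}\le9\ell$. This chain has class $k+1$, so it satisfies $\mathcal G$ with probability at least $1/2$. On $\mathcal G$, the first positive value of $z_k$ is at most $4\ell$. From then on, while $z_k\le5\ell$, a jump of particle $k$ is either forbidden or excluded by \eqref{e:short}. So $z_k\le4\ell+2n$ as long as the push is at most $2$, and there is no escape.

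We now compare the two chains. At a step with the extra prohibition, the first chain avoids $J_k$ with conditional probability at least $\max(1-Cr_k,1/n!)\ge e^{-C'r_k}$. At these steps $0<z_{k+1}\le9\ell$, so the $r_k$ sum to at most $18\ell+1$ by \eqref{e:move}. Hence the probability of any path under the first chain is at least $e^{-C\ell}$ times its probability under the second. This proves \eqref{e:weak}.

{\bf Step 3: A long run consists of many escapes.}
Put $b'=\ell^3$ and $\Lambda=2nb'$. We claim that for a chain of class $k$ and any integer $M\ge1$,
\begin{equation}\label{e:amplify}
\PP\big(\exists\, s\le t\le t_b:\ \pi_k(s,t)\le2,\ \hat z_k(t)-\hat z_k(s)>M\Lambda+1\big)\le \frac Cb+b\,\theta(b')^M .
\end{equation}

For $\lambda\ge0$ let $\tau_\lambda$ be the first time at which $z_k>\lambda$. At that time, let $j'$ be the least of $k,k+2,\dots,j$ with $u_{j'}\ge b'$. If we translate the positions so that $z_{j'}=0$, the state has a $(j',b')$-window. Let $E_\lambda$ be the event that $\tau_\lambda$ and $j'$ exist, that $z_{j'}(\tau_\lambda)+b'\le\lambda+\Lambda$, and that particle $k$ escapes for this new window. Its conditional probability at time $\tau_\lambda$ is at most $\theta(b')$, and it is decided by time $\tau_{\lambda+\Lambda}$. Hence $E_\lambda\cap E_{\lambda+\Lambda}\cap\dots\cap E_{\lambda+(M-1)\Lambda}$ has probability at most $\theta(b')^M$.

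Suppose now that $\mathcal G$ holds and that $s,t$ are as in \eqref{e:amplify}. The integer $\lambda_0=\lceil\hat z_k(s)\rceil$ has fewer than $b$ possible values. It suffices to show that $E_\lambda$ holds for $\lambda=\lambda_0+a\Lambda$, $0\le a<M$. For such $\lambda$ we have $s<\tau_\lambda\le\tau_{\lambda+\Lambda}\le t$ and $\lambda+\Lambda<H_k$.

By \eqref{e:short}, $z_k(\tau_\lambda)\le\lambda+4\ell$. Move up from particle $k$. The gaps $u_k,u_{k+2},\dots$ met before $u_{j'}$ are less than $b'$, and the gaps $u_{k+1},u_{k+3},\dots$ are at most $\ell$ by b). Since $z_{j+1}\ge b$, the index $j'$ exists, and $z_{j'}(\tau_\lambda)+b'\le\lambda+\Lambda$.

It remains to check the time limit. Let $t'=\tau_\lambda+\lceil e^{2\ell}\rceil$, so that $t'-\tau_\lambda\le t_{b'}$. If $\tau_{\lambda+\Lambda}\le t'$, we are done. Otherwise $z_{k+1}(t')>H_{k+1}$, by \eqref{e:quick} if $k<j$ and trivially if $k=j$. By \eqref{e:short}, particle $k$ does not jump between $t'$ and $\tau_{\lambda+\Lambda}$, and so gains at most $2n$. Hence $z_k(t')\ge\lambda+\Lambda-2n\ge z_{j'}(\tau_\lambda)+b'/2$. Thus $E_\lambda$ holds, and \eqref{e:amplify} follows.

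{\bf Step 4: Conclusion.}
First take $M=\lfloor\sqrt b\rfloor$ in \eqref{e:amplify}. Since $\ell(b')=(3\beta\log\log b)^\beta$, the bound \eqref{e:weak} gives $\theta(b')^M\le\exp(-b^{1/4})$. Since $M\Lambda+1<b/2$, we find that $\theta(b)=O(1/b)$. In particular $\theta(b')\le1/2$ for all large $b$.

Now take $M=\lceil\log^2b\rceil$ in \eqref{e:amplify}. The right side is $O(1/b)$, and $M\Lambda+1\le(\log b)^{3\beta+3}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:parity}}
Start the fiber chain at $y=(1,\dots,1)$, which has an $(n,b)$-window for every $b$. By the Borel--Cantelli lemma, the events of Proposition~\ref{p:pair} almost surely hold for all large $b$ that are powers of two. For large $t$, choose such a $b$ with
\[
e^{2\ell(b)}\le t<e^{2\ell(2b)}.
\]
Note that then $t\le t_b$.

Let $n$ be even. Then \eqref{e:quick} with $k=2$ gives $z_1(t)>b/2$, and so $z_1(t)/\log t\to\infty$. Since $x(t)\cdot y(t)$ is constant, i) follows.

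Let $n$ be odd. Then \eqref{e:quick} with $k=3$ gives $z_2(t)>b/2$, so that $x_k(t)\to0$ for $k\ge2$. Particle $1$ receives no push, so a) gives $z_1(t)\le\ell(b)$. Therefore $\sum_tr_1(t)<\infty$. By the conditional Borel--Cantelli lemma, $J_1$ occurs only finitely often. That is, the first coordinate of $x(t)$ is eventually the largest. From then on $y_1(t)$ is constant, and $x_1(t)$ decreases to a limit $\gamma(x)$. For each $t$ the product $x_1(t)y_1(t)$ has the standard exponential law. So does its almost sure limit, and hence $\gamma(x)>0$.

Finally, $\gamma\circ T=\gamma$ and $\gamma(\lambda x)=\lambda\gamma(x)$. So $\gamma$ is a nonconstant invariant function. \qed

\section{Recurrence of the fibers implies ergodicity in dimension four}\label{s:four}
In this section $n=4$.

\subsection{Statement of second main result}

\begin{Thm}\label{t:four}
The map $T_4$ is ergodic with respect to Lebesgue measure on $(0,\infty)^4$. The Daniels--Parry map $\overline T_4$ is conservative and ergodic.
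\end{Thm}

Let $\tau\ge0$ be the first step at which $J_2$ occurs, and let $\Delta=z_4(\tau+1)-z_4(0)$. Let $I$ be the event that $\tau<\infty$ and no $J_1$ occurs at a step before $\tau$. We first estimate these quantities, then prove recurrence in Proposition~\ref{p:rec}, and finally deduce ergodicity.

\subsection{Three local estimates}

\begin{Lem}\label{l:adjacent}
Let $k\in\{1,2\}$, $u_k(0)\le K$ and $U=u_{k+1}(0)$. With probability at least $1-Ce^{-cU}$, the first $J_k$ occurs at a step $s\le Ce^{0.41U}$, no $J_{k+1}$ occurs at a step $t\le s$, and $\sum_{t\le s}r_{k+1}(t)\le Ce^{-U/10}$. Here $C$ depends on $K$.
\end{Lem}

\begin{proof}
Let $s$ be the first step at which $J_k$ or $J_{k+1}$ occurs, or $\sum_{t\le s}r_k(t)>U/10$. Up to time $s$, particle $k+1$ gains at most $0.4\,U$. So $u_k(t)\le K+0.4\,U$ and $u_{k+1}(t)\ge0.6\,U$ for $t\le s$. It follows that $s\le Ue^{K+0.4U}$, and that $\sum_{t\le s}r_{k+1}(t)\le Ce^{-U/10}$. Up to a constant, the latter also bounds the probability of a $J_{k+1}$ at a step $t\le s$. By \eqref{e:clock}, the sum of the $r_k$ passes $U/10$ without a $J_k$ with probability at most $e^{-cU}$.
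\end{proof}

Let
\[
S=\{u_2\le1\}\cup\{u_3\le e^{-u_2}\}.
\]
A step with $J_2$ leads to a state $y'\in S$. Indeed, one of $y_{\sigma3}=y_3'-y_2'$ and $y_{\sigma4}=y_4'-y_3'$ is then at most $y_2'$. Similarly, for $k\in\{1,2\}$, a step with $J_k$ but without $J_{k+1}$ leads to a state with $u_k\le1$. Lemma~\ref{l:adjacent} gives
\begin{align}
\PP_y(I)&\le Ce^{-cu_2}&&\text{if }u_1\le1,\label{e:I}\\
\PP_y(\Delta>d)&\le Ce^{-cu_3}/\min(d,1)&&\text{if }y\in S,\ d>0 .\label{e:small}
\end{align}
(When $y\in S$ has $u_2>1$, we have $u_3\le1$ and \eqref{e:small} is trivial.)

\begin{Lem}\label{l:lost}
For every $y$ and $d\ge0$, we have $\PP_y(I\cap\{\Delta>d\})\le Ce^{-cd}$.
\end{Lem}

\begin{proof}
Normalize so that $z_4(0)=0$, and let $d$ be large. By \eqref{e:clock}, outside an event of probability $e^{-cd}$, on $I$ we have $\pi_2(0,\tau)\le d/40$, and so $z_2(\tau)\le d/10$. The steps of $z_4$ are at most $\log4$, so $\Delta>d$ implies $z_4(\tau)>d-2$.

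Let $i\ge d-3$ be an integer. While particle $4$ is in $[0.9\,i,i)$, it receives a push of at least $(0.1\,i-2)/4$. So, outside an event of probability $Ce^{-ci}$, a $J_3$ occurs in that period, and $z_3\ge0.9\,i$ whenever $z_4\ge i$. By \eqref{e:move} there are at most $Ce^{0.1i}$ times with $z_4\in[i,i+1)$, $z_3\ge0.9\,i$ and $z_2\le d/10$. At each of them, $J_2$ has conditional probability at most $Ce^{d/10-0.9i}$. Summing over $i$ proves the lemma.
\end{proof}

The third estimate describes the pair $(2,3)$ traveling from particle $1$ to a distant particle $4$.

\begin{Lem}\label{l:cross}
Given $K\ge1$ and $\varepsilon>0$, there is $K'$ with the following property. If $u_1,u_2\le K$ and $u_3=U$ is large enough, then with probability at least $1-\varepsilon$ the chain reaches $\{u_2,u_3\le K'\}$, and $D\ge U/2$ up to and including that time.
\end{Lem}

\begin{proof}
Here constants depend on $K$. Apply Lemma~\ref{l:adjacent} with $k=2$ repeatedly, as long as $u_3>K'$. A successful application ends with $u_2\le1$. It raises $z_3$ by at least $e^{-K}/2$, and $z_4$ by at most $Ce^{-K'/10}$. So for large $K'$ it lowers $u_3$ by at least $e^{-K}/4$. Summing two geometric series, we see that the chain reaches $\{u_2,u_3\le K'\}$ by time $Ce^{0.41U}$, with probability at least $1-Ce^{-cK'}$.

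Now normalize so that $z_3(0)=0$, and apply Proposition~\ref{p:pair} with $j=3$ and $b=U$. By a), it is likely that $z_1(t_b)\le\ell$. By b), it is likely that $r_2\ge e^{-\ell-K}$ while $z_2\le U/2$ and $t\le t_b$, and hence that $z_2(t_b)>U/2$. After time $t_b$, and until the next $J_1$, we then have $r_1\le e^{\ell-U/2}$. So the probability of such a $J_1$ before time $Ce^{0.41U}$ tends to zero as $U\to\infty$. Without one, $D\ge U-\ell$ throughout.
\end{proof}

\subsection{Comparison with two Euclidean algorithms}
Until step $\tau$, each digit is a pair of digits for the case $n=2$. This lets us compare the chain with a product of two Euclidean chains.

\begin{Lem}\label{l:race}
Take two independent fiber chains for $n=2$, with all initial positions in $[-X,0]$. Let $Z'(t)$ and $Z''(t)$ be the positions of their upper particles. With probability at least $1-Ce^{-c\sqrt d}$, there is a time $t$ with
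\[
Z''(t)\le e^{X+d}-d\quad\text{and}\quad Z'(t)\ge Z''(t)+d .
\]
\end{Lem}

\begin{proof}
We may assume that $d$ is large. For the first chain let $\omega=\min x/\max x$, with partial quotients $a_i$ and convergents $p_i/q_i$. Put $A_i=a_1+\dots+a_i$. At time $A_i$, the coordinate $y_2$ is a combination of $q_i$ and $p_i$ whose coefficients are the two initial rates. Hence
\[
\log q_i-X\le Z'(A_i)\le\log q_i+1 .
\]
With $\lambda=y_2(0)/y_1(0)\le e^X$, the density of $\omega$ is $\lambda(1+\lambda\omega)^{-2}+\lambda(\lambda+\omega)^{-2}$. So $a_1>M$ has probability at most $2e^X/M$. The density varies by a factor of at most $4$ on each interval where $a_1$ is constant. By (CF1), given any nonempty initial string of partial quotients, the law of the remaining ones is comparable to Gauss measure, with absolute constants. Define $B_i$ likewise for the second chain.

Let $N_i=\lceil e^{X+i\sqrt d}\rceil$ and $N_i^*=N_i+\lceil N_i^{3/4}\rceil$. Outside an event of probability $Ce^{-c\sqrt d}$, we have $A_1,B_1\le N_1$, and for all $2\le i\le\sqrt d-1$,
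\begin{gather*}
|A_{N_{i-1}}-B_{N_{i-1}}|\le N_i,\qquad A_{N_i^*}-A_{N_i}\le N_i,\\
Z'(A_{N_i^*})\ge\kappa N_i^*-CN_i^{2/3},\qquad Z''(B_{N_i})\le\kappa N_i+CN_i^{2/3}.
\end{gather*}
For the first line, truncate the partial quotients at $N_i$ and use (CF2). The two failure probabilities are $O(N_{i-1}/N_i)$ and $O(N_i^{-1/4}\log N_i)$. For the second line, (CF3) gives failure probability $O(N_i^{-1/3})$.

Given the first $N_{i-1}$ partial quotients of both chains, the event
\[
(B_{N_i}-B_{N_{i-1}})-(A_{N_i}-A_{N_{i-1}})\ge2N_i
\]
has probability at least $c$. This is because, by (CF4), the normalized difference of two independent Gauss sums tends to a Cauchy law. So the event occurs for some $i$ in our range, except with probability $Ce^{-c\sqrt d}$. For that $i$ we have $B_{N_i}\ge A_{N_i^*}$, and $t=B_{N_i}$ has the required properties.
\end{proof}

\begin{Lem}\label{l:flight}
For every $y$, the time $\tau$ is almost surely finite, and
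\[
\PP_y\Big(\max_{t\le\tau}u_3(t)>D(y)+d\Big)\le Ce^{-c\sqrt d}.
\]
\end{Lem}

\begin{proof}
Normalize so that $z_4(0)=0$. Put $X=D(y)$ and $N=e^{X+d}$. Let $s$ be the first time at which $z_4>N$. It is bounded, as $y_4$ gains at least $y_3(0)$ at each step.

Let $\widetilde\PP$ be the law of two independent chains $(\tilde y_1,\tilde y_2)$ and $(\tilde y_3,\tilde y_4)$ for $n=2$, started at $y$. Along any word without $J_2$ we have $y_k=\tilde y_k$ for $k=1,2$, and $y_k\ge\tilde y_k$ for $k=3,4$. By \eqref{e:p}, the $\PP_y$-probability of such a word of length $t$ is its $\widetilde\PP$-probability times
\[
\rho_t=\frac{\tilde y_3(t)\,\tilde y_4(t)}{y_3(t)\,y_4(t)}\le1 .
\]
Stop at time $s$, or earlier if $\rho_t\le e^{-d}$. This gives
\[
\PP_y(\tau\ge s)\le e^{-d}+\widetilde\PP\big(\rho_t>e^{-d}\text{ for all }t\le s\big).
\]
On the last event, $\tilde z_4(s)>N-d$, and $\tilde z_4(t)>z_4(t)-d\ge\tilde z_2(t)-d$ for all $t\le s$. So there is no time as in Lemma~\ref{l:race}, and $\PP_y(\tau\ge s)\le Ce^{-c\sqrt d}$. In particular $\tau<\infty$ almost surely.

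Next let $R=y_4/y_3$ and $|y|=\sum y_i$. Since $\sigma4=i$ with probability $y_i/|y|$, the mean of $R$ after one step is
\[
\sum_i\frac{y_i}{|y|-y_i}\le R+3r_3 .
\]
Also $\sum_{t<s}r_3(t)\le2N+1$. By optional stopping, $R$ exceeds $e^{X+2d}$ by time $s$ with probability at most $(e^X+6N+3)e^{-X-2d}\le Ce^{-d}$. Replacing $d$ by $d/2$ completes the proof.
\end{proof}

\subsection{Recurrence}

\begin{Prop}\label{p:rec}
For every $y$, we have $\liminf D(y(t))<\infty$ almost surely.
\end{Prop}

\begin{proof}
The matrices $M_w$ are nonnegative, so changing $y$ alters $D(y(t))$ by a bounded amount. The set of $x$ with $D(y(t))\to\infty$ therefore does not depend on $y$. Suppose that it has positive measure.

Consider last visits to $\{D\le1\}$. They give a set $W\subset\Omega$ with $0<m(W)<\infty$, whose points never return to $W$ and satisfy $D(y(t))\to\infty$. By shrinking $W$, we may assume that the $|\log\xi_k|$ are bounded on it. As $\mathcal T$ is bijective, the sets $\mathcal T^tW$ are disjoint. Hence for any $E\subset\Omega$,
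\begin{equation}\label{e:flux}
m\{w\in W:\text{ the forward orbit of $w$ meets }E\}\le m\Big(E\cap\bigcup_{t\ge0}\mathcal T^tW\Big)\le m(E).
\end{equation}

{\bf Step 1: Escaping orbits pass through a bounded box at each scale.}
Let
\[
B_X=\{u_2\le K,\ u_3\le K,\ X-2K\le D\le X\}.
\]
We claim that for some $K$, and all large $X$, the orbits of at least half of $W$ meet $B_X$.

Almost every orbit has infinitely many steps with $J_2$, and each of them leads into $S$. For large $X$, three quarters of $W$ has $D\le X$ just after the first such step. Since $D\to\infty$, these orbits meet
\[
E=\{y\in S,\ D(y)\le X<D(y(\tau+1))\}\subset\Omega .
\]
Put $d=X-D(y)$, and use $d,u_2,u_3$ as coordinates. On $E$ we have $\Delta>d$. By \eqref{e:small} and the trivial bound $1$,
\[
\PP_y(E)\le Ce^{-cu_3}\min(d,1)^{-1/2}.
\]
Let $E'$ be the part of $E$ where $I$ holds or $\max_{t\le\tau}u_3(t)>X-K$. For $d>2K$, Lemmas~\ref{l:lost} and~\ref{l:flight} give $\PP_y(E')\le Ce^{-c\sqrt d}$. Together with the previous bound, this yields $\PP_y(E')\le Ce^{-cu_3-c\sqrt d}$. The integral of $e^{-cu_3}\,du_2\,du_3$ over $S$ is finite, and the part where $\max(u_2,u_3)>K$ contributes at most $Ce^{-cK}$. Therefore
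\[
m(E'\setminus B_X)\le Ce^{-c\sqrt K}.
\]

Now take a point of $E\setminus E'$, and follow it to just after the last $J_1$ before step $\tau$. It then lies in
\[
E''=\{u_1\le1,\ u_3\le X-K,\ D(y(\tau+1))>X\}\cap I .
\]
Put $v=X-u_3\ge K$. On $E''$ we have $\Delta>v-u_2-1$. So \eqref{e:I} and Lemma~\ref{l:lost} give $\PP_y(E'')\le Ce^{-c(u_2+v)}$, and $m(E'')\le Ce^{-cK}$.

Both bounds are uniform in $X$. Fix $K$ so that their sum is below $m(W)/4$. The claim follows from \eqref{e:flux}.

{\bf Step 2: Reversing time.}
By Step 1 and \eqref{e:flux}, the points of $B_X$ whose backward orbit meets $W$ have measure at least $m(W)/2$. Since $m(B_X)\le2K^3$, half of this measure remains if we bound the $|\log\xi_k|$ by a large constant independent of $X$. On such points $\iota$ reverses the order of the gaps $u_1,u_2,u_3$, up to bounded errors. Also, $D$ is bounded on $\iota W$.

By \eqref{e:reverse}, there is thus $K_1\ge1$, independent of $X$, such that the box
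\[
\{u_1,u_2\le K_1,\ |u_3-X|\le K_1\}
\]
contains a set of measure $m(W)/4$ whose forward orbits meet $\{D\le K_1\}$. This box has bounded measure. So it contains a state from which the chain reaches $\{D\le K_1\}$ with probability at least some $c_1>0$, independent of $X$.

{\bf Step 3: Return from the boxes $B_X$.}
Apply Lemma~\ref{l:cross} to this state, with $\varepsilon=c_1/2$. By the strong Markov property, there are states $y^*$ with $u_2,u_3$ bounded and $D(y^*)$ arbitrarily large, from which the chain reaches $\{D\le K_1\}$ with probability at least $c_1/2$.

Let $X=D(y^*)$ and $y\in B_X$. After scaling, $e^{-K_2}y^*\le y\le y^*$ in each coordinate, with $K_2$ independent of $X$. Then $\PP_y\ge e^{-4K_2}\,\PP_{y^*}$, and along any word the two values of $D$ differ by at most $K_2$. Put $L=K_1+K_2$. We have found $X_i\to\infty$ such that, from every state of every $B_{X_i}$, the chain reaches $\{D\le L\}$ with probability bounded below.

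{\bf Step 4: Conclusion.}
By Step 1, a subset of $W$ of positive measure has orbits that meet infinitely many $B_{X_i}$. By Step 3 and L\'evy's zero--one law, almost all of these orbits visit $\{D\le L\}$ infinitely often. This contradicts $D(y(t))\to\infty$.
\end{proof}

\subsection{Ergodicity}

\begin{proof}[Proof of Theorem~\ref{t:four}]
Each set $\{D\le L\}$ has finite $m$-measure. So almost every point of a wandering set in $\Omega$ visits it only finitely often. By Proposition~\ref{p:rec}, wandering sets are null. Thus $\mathcal T$ is conservative on $\Omega$, and so is its factor $\overline T_4$.

Let $A=T^{-1}A$, and set $h(y)=\PP_y(A)$. This function is bounded, is harmonic for the fiber chain, and is uniformly continuous in $z$. It suffices to show that $h$ is constant. Indeed, $h(y)/\prod y_k$ is the Laplace transform of the indicator of $A$, which is then constant too.

Let $g$ be any bounded harmonic function, and $g_\infty=\lim g(y(t))$. The martingale $g(y(t))$ has square summable increments in $L^2$. So, for every word $w$,
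\[
\sum_tp(y(t),w)\,\big(g(M_wy(t))-g(y(t))\big)^2<\infty\quad\text{almost surely}.
\]
By Proposition~\ref{p:rec}, there are times $s_\nu\to\infty$ at which $D$ is bounded. At these times $p(y(s_\nu),w)$ is bounded below. Hence, almost surely,
\begin{equation}\label{e:words}
g(M_w\,y(s_\nu))\to g_\infty\quad\text{for every word }w .
\end{equation}

We first show that $h$ is invariant under scaling. Let $\sigma=(1\,2)(3\,4)$, and let $M$ be $M_\sigma$ or $M_\sigma M_{\mathrm{id}}$. Then $M$ is block lower triangular, with a positive lower block. Its two diagonal blocks both equal
\[
\begin{pmatrix}0&1\\1&1\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}1&1\\2&1\end{pmatrix},
\]
with leading eigenvalue $\lambda=(1+\sqrt5)/2$ or $\lambda=1+\sqrt2$, respectively. The entries of $M^i$ in these three blocks are asymptotic to positive multiples of $\lambda^i$ or $i\lambda^i$. So $(M^{i+1}y)_k/(M^iy)_k\to\lambda$, uniformly in $y$.

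The function $g(y)=h(\lambda y)-h(y)$ is bounded and harmonic. By uniform continuity,
\[
g(M^iy)=h(M^{i+1}y)-h(M^iy)+o(1)\qquad(i\to\infty),
\]
uniformly in $y$. Applying \eqref{e:words} to both $g$ and $h$ gives $g_\infty=0$, and so $g=0$. The two values of $\lambda$ are multiplicatively independent, and $h$ is continuous. So $h$ is invariant under all scalings.

Finally, let $M$ be the matrix of the order reversing permutation. Its square is positive, so the direction of $M^iy$ tends to that of the Perron vector $v$, uniformly in $y$. By \eqref{e:words}, $h_\infty=h(v)$ almost surely, from any initial state. Hence $h$ is constant. Thus $T_4$ is ergodic, and so is its factor $\overline T_4$.
\end{proof}

\section{Application: Odd dimensions reduce to even ones}\label{s:app}
We now describe the odd dimensional algorithm on an absorbing set. For $n=3$ this is the attractor found by Nogueira \cite{N}.

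\begin{Prop}\label{p:odd}
Let $n$ be odd. The function $F(w)=\sum_{t\ge0}\max(T_{n-1}^tw)$ is finite for almost every $w\in(0,\infty)^{n-1}$. The map
\[
\Phi(\gamma,w)=(\gamma+F(w),\,w),\qquad \gamma>0,
\]
is injective and preserves Lebesgue measure. It satisfies $T_n\Phi(\gamma,w)=\Phi(\gamma,T_{n-1}w)$, and almost every $T_n$-orbit enters its image.
\end{Prop}

\begin{proof}
The finiteness of $F$ follows from Theorem~\ref{t:parity}\,i), and $\Phi$ is a shear. When $x_1>\max w$ we have $T_n(x_1,w)=(x_1-\max w,\,T_{n-1}w)$, which gives the conjugacy. By Theorem~\ref{t:parity}\,ii), almost every orbit reaches a point $(x_1,w)$ after which the first coordinate is always the largest. Its limit is then $x_1-F(w)$, and this is positive.
\end{proof}

\begin{Cor}
The invariant sets of $T_5$ are exactly the sets $\{\gamma\in E\}$, with $E\subset(0,\infty)$ measurable. The Daniels--Parry map $\overline T_5$ is ergodic but not conservative.
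\end{Cor}

\begin{proof}
By Proposition~\ref{p:odd}, an invariant set is determined by its preimage under $\Phi$. This preimage is invariant under $\mathrm{id}\times T_4$. By Theorem~\ref{t:four}, it has the form $E\times(0,\infty)^4$. If the set is a union of rays, then $E$ is invariant under dilations, because $\Phi$ commutes with them. So $E$ is null or conull. Finally, almost every $\overline T_5$-orbit converges to the first coordinate axis, so $\overline T_5$ is not conservative.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} P.~Arnoux and A.~Nogueira, \emph{Mesures de Gauss pour des algorithmes de fractions continues multidimensionnelles}, Ann. Sci. \'Ecole Norm. Sup. (4) 26 (1993), 645--664.

\bibitem{CKS} K.~Calta, C.~Kraaikamp and T.~A.~Schmidt, \emph{Proofs of ergodicity of piecewise M\"obius interval maps using planar extensions}, arXiv:2208.03807.

\bibitem{CN} J.~Chaika and A.~Nogueira, \emph{Classical homogeneous multidimensional continued fraction algorithms are ergodic}, arXiv preprint, 2013.

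\bibitem{D} H.~E.~Daniels, \emph{Processes generating permutation expansions}, Biometrika 49 (1962), 139--149.

\bibitem{F} C.~Fougeron, \emph{Dynamical properties of simplicial systems and continued fraction algorithms}, arXiv preprint, 2020.

\bibitem{IK} M.~Iosifescu and C.~Kraaikamp, \emph{Metrical Theory of Continued Fractions}, Kluwer, Dordrecht, 2002.

\bibitem{K} S.~P.~Kerckhoff, \emph{Simplicial systems for interval exchange maps and measured foliations}, Ergodic Theory Dynam. Systems 5 (1985), 257--271.

\bibitem{L} P.~L\'evy, \emph{Fractions continues al\'eatoires}, Rend. Circ. Mat. Palermo (2) 1 (1952), 170--208.

\bibitem{MN} T.~Miernowski and A.~Nogueira, \emph{Exactness of the Euclidean algorithm and of the Rauzy induction on the space of interval exchange transformations}, Ergodic Theory Dynam. Systems 33 (2013), 221--246.

\bibitem{N} A.~Nogueira, \emph{The three-dimensional Poincar\'e continued fraction algorithm}, Israel J. Math. 90 (1995), 373--401.

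\bibitem{Pa} W.~Parry, \emph{Ergodic properties of some permutation processes}, Biometrika 49 (1962), 151--154.

\bibitem{Po} H.~Poincar\'e, \emph{Sur une g\'en\'eralisation des fractions continues}, C. R. Acad. Sci. Paris 99 (1884), 1014--1016.

\bibitem{S} F.~Schweiger, \emph{Multidimensional Continued Fractions}, Oxford University Press, Oxford, 2000.

\end{thebibliography}

\end{document}
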